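\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\AI}{\mathrm{AI}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\wf}{\mathrm{WF}}
\newcommand{\wm}{\mathrm{wm}}
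\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Local-Global Principle for Wavefront Sets]{A Reciprocity Obstruction to the Local-Global Principle for Wavefront Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, we show that the wavefront set of a cuspidal automorphic representation with a generic Arthur parameter is not determined by the maximal orbits in its local wavefront sets. For every $n\geq 2$ and every quadratic extension $K/F$ of number fields, we construct in Theorem \ref{thm:fail} an everywhere tempered cuspidal representation of the split group $\SO_{2n+1}$ that has a generalized Whittaker model for the subregular orbit attached to $K$ at every place, while its Fourier coefficients along this orbit vanish identically. The cause is a product formula for root numbers finer than those of the Gan-Gross-Prasad conjecture (Theorem \ref{thm:obs}). For parameters over $\BQ$ with complex multiplication by $K$, we prove in every rank that there is no other obstruction (Theorem \ref{thm:only}). On the Lie algebra, the same phenomenon is a Brauer-Manin obstruction on a Slodowy slice, and for simply connected groups we confine such obstructions to a short list of nilpotent orbits (Theorem \ref{thm:slice}).
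\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:I}

The wavefront set of an irreducible representation $\pi_v$ of a reductive group over a local field is a finite collection of rational nilpotent orbits. It can be defined by the singularity of the Harish-Chandra character at the identity (\cite{H81}), or by the generalized Whittaker models of $\pi_v$ (\cite{MW87}). We write $\wf_\wm(\pi_v)$ for the second version. For classical groups and generic $L$-parameters, D. Jiang, D. Liu and L. Zhang conjectured in \cite{JLZ25} that the maximal members of both sets can be computed from the enhanced $L$-parameter of $\pi_v$ by means of root numbers. Together with Z. Luo and J.-J. Ma, they proved in \cite{JLLMZ} that the descents of $\pi_v$ match the descents of its parameter, and they established a large part of the conjecture for real groups.

One of the main motivations for this local theory is global. Let $F$ be a number field and $\pi=\otimes_v\pi_v$ a cuspidal automorphic representation of a reductive group over $F$. The {\bf global wavefront set} $\wf(\pi)$ consists of the $F$-rational nilpotent orbits along which $\pi$ has a nonzero Fourier coefficient (see \cite{GGS17}). It is this set that enters the twisted automorphic descent and the global Gan-Gross-Prasad conjecture (\cite{JZ20}). A nonzero Fourier coefficient yields a generalized Whittaker functional at each place, so that
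\begin{equation}\label{incl}
\wf(\pi)\subset\wf_\loc(\pi):=\{\CO \mid \CO\in\wf_\wm(\pi_v)\text{ for all }v\}.
\end{equation}
The local theory computes the global wavefront set exactly to the extent that \eqref{incl} is an equality.

Equality is known to fail when a Fourier coefficient is governed by a single central $L$-value. This happens for the metaplectic cover of $\mathrm{SL}_2$ (\cite{W91}), and hence for the non-tempered Saito-Kurokawa representations. The situation looks different when $\pi$ has a generic Arthur parameter and the stabilizer of the orbit contains an anisotropic torus. Infinitely many twisted $L$-values are then available, and one nonzero value suffices. Moreover, in the case considered below, the local conditions and Arthur's multiplicity formula force the root number of every twisted summand of the parameter to be $+1$ (Proposition \ref{prop:visible}). It is therefore natural to expect a local-global principle. The purpose of this paper is to show that it is false, and to identify the missing condition.

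\subsection{Subregular orbits and root numbers}\label{ssec:setup}

Let $\BA$ be the adele ring of $F$, and let $G$ be the split group $\SO_{2n+1}$ over $F$, with $n\geq 2$. A quadratic field extension $K/F$ determines an $F$-rational nilpotent orbit $\CO_K$ with partition $[2n-1,1,1]$, whose stabilizer contains the torus $T=K^\times/F^\times$. Let $\pi$ be a cuspidal representation of $G(\BA)$ with a generic Arthur parameter
\[
\varphi=\tau_1\boxplus\cdots\boxplus\tau_s.
\]
Denote by $\CX_v(\pi,K)$ the set of unitary characters of $T(F_v)$ for which $\pi_v$ has a Bessel model, that is, the set of unitary descents of $\pi_v$ along $\CO_K$. If it is non-empty, then $\CO_K\in\wf_\wm(\pi_v)$. Let $\CX(\pi,K)$ be the set of families $\chi=(\chi_v)$ with $\chi_v\in\CX_v(\pi,K)$ for all $v$ and $\chi_v$ unramified for almost all $v$.

Let $\CJ(\pi,K)$ be the set of conjugate self-dual cuspidal constituents of the base changes of $\tau_1,\dots,\tau_s$ to $K$. For $\Pi\in\CJ(\pi,K)$ there are local root numbers $\eps_v(\Pi\otimes\chi_v)\in\{\pm1\}$, almost all equal to $1$ (Section \ref{ssec:eps}). We define
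\begin{equation}\label{Xeps}
\CX(\pi,K)^\eps:=\Big\{\chi\in\CX(\pi,K)\ \Big|\ \prod_v\eps_v(\Pi\otimes\chi_v)=1\text{ for all }\Pi\in\CJ(\pi,K)\Big\}.
\end{equation}
The families in \eqref{Xeps} are not required to be automorphic. They play the role of the adelic points of a variety, and $\CX(\pi,K)^\eps$ plays the role of its Brauer-Manin set.

\begin{thm}[Reciprocity Obstruction]\label{thm:obs}
If $\CO_K\in\wf(\pi)$, then $\CX(\pi,K)^\eps\neq\emptyset$. If no $\tau_i$ is automorphically induced from $K$, then $\CX(\pi,K)^\eps=\CX(\pi,K)$.
\end{thm}

Thus, for a given $\pi$, the new condition concerns only finitely many fields $K$.

\subsection{Main results}\label{ssec:main}

Our main theorem says that the obstruction occurs in every rank, over every number field, and for arbitrarily many orbits at once.

\begin{thm}[Failure of the Local-Global Principle]\label{thm:fail}
Let $K_1,\dots,K_r$ be distinct quadratic extensions of a number field $F$, all inert at a finite place $v_0$, and let $n\geq 2r$. There is a cuspidal representation $\pi$ of $\SO_{2n+1}(\BA)$ with a generic Arthur parameter such that
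\begin{enumerate}
\item $\pi_v$ is tempered for all $v$, and is generic if and only if $v\neq v_0$;
\item $\CX_v(\pi,K_j)\neq\emptyset$ for all $v$ and $j$, and each $\CO_{K_j}$ is a maximal member of $\wf_\loc(\pi)$;
\item none of $\CO_{K_1},\dots,\CO_{K_r}$ belongs to $\wf(\pi)$.
\end{enumerate}
If $r=1$ and $n$ is even, the transfer of $\pi$ to $\GL_{2n}(\BA)$ can be taken to be cuspidal.
\end{thm}

We propose the following replacement for the local-global principle.

\begin{conj}[Global Subregular Wavefront Set]\label{conj:main}
Let $\pi$ be a cuspidal representation of $G(\BA)$ with a generic Arthur parameter. Then $\CO_K\in\wf(\pi)$ if and only if $\CX(\pi,K)^\eps\neq\emptyset$.
\end{conj}

We do not prove Conjecture \ref{conj:main} in general. Its ``if'' part asserts the non-vanishing of a central value in a family of character twists of $L$-functions of arbitrarily large degree. We do prove it, in every rank, for a class of parameters in which the number of sign conditions is as large as possible.

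\begin{thm}\label{thm:only}
Assume that $F=\BQ$, that $K$ is imaginary quadratic, and that every $\tau_i$ is automorphically induced from a Hecke character of $K$. Then Conjecture \ref{conj:main} holds for $\pi$ and $K$.
\end{thm}

\begin{cor}\label{cor:twins}
Let $K$ be an imaginary quadratic field and $n\geq2$. There are everywhere tempered cuspidal representations $\pi^+$ and $\pi^-$ of $\SO_{2n+1}(\BA_\BQ)$ such that
\begin{enumerate}
\item $\pi^+_v\cong\pi^-_v$ if $v$ does not split in $K$, and both are generic if $v$ splits in $K$;
\item $\CO_K\in\wf(\pi^+)$ and $\CO_K\notin\wf(\pi^-)$.
\end{enumerate}
In particular, $\wf_\wm(\pi_v^+)$ and $\wf_\wm(\pi_v^-)$ have the same maximal members for all $v$, but $\wf(\pi^+)$ and $\wf(\pi^-)$ do not.
\end{cor}

On the Lie algebra, the comparison with the Brauer-Manin set becomes literal. For regular tempered representations, local wavefront sets are governed by the intersections of a regular semisimple adjoint orbit with the Slodowy slices (\cite{Hb12}; see \cite{T24} for the $p$-adic setting). Let $G'$ be a semisimple group over $F$ with Lie algebra $\Fg'$, let $\{h,e,f\}$ be an $\mathfrak{sl}_2$-triple in $\Fg'(F)$, and let $X\in\Fg'(F)$ be regular semisimple. The analogue of equality in \eqref{incl} is the Hasse principle for the smooth variety
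\[
Z(X,f):=\{g\in G' \mid \Ad(g)X\in f+\Fg'^{\,e}\}.
\]

\begin{thm}[Slodowy Slices]\label{thm:slice}
\mbox{}
\begin{enumerate}
\item Let $G'$ be the split group $\SO_{2n+1}$ with $n\geq2$, or $\Spin_{2n+1}$ with $n\geq3$, and let $f\in\CO_K$. There is a regular semisimple $X$ such that $Z(X,f)$ has points over every $F_v$ and has no $F$-point, because of a Brauer-Manin obstruction.
\item Let $G'$ be simply connected and absolutely almost simple, and let $f$ be non-regular. Assume that the geometric orbit of $f$ is not one of the following: the subregular orbit in type $B_n$ or $F_4$; an orbit $[n,n]$ or $[2n-2i,2i]$ in type $C_n$; an orbit of dimension $8$ or $10$ in type $G_2$. Then $\Br(F)\to\Br(Z(X,f))$ is surjective for every regular semisimple $X$.
\end{enumerate}
\end{thm}

The list in (2) is the one found by M. Lehn, Y. Namikawa, C. Sorger and D. van Straten (\cite{LNSS}) in their study of Poisson deformations, and our proof rests on their computation. It suggests why the subregular orbits of odd orthogonal groups are the place to look, and that unitary groups carry no obstruction of this kind.

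Some ingredients of this paper are known in other settings. An $L$-function induced from $K$ factors after an anticyclotomic twist, and the factors have their own signs. For $\GL_2$ this is the exceptional case in the work of C. Cornut and V. Vatsal (\cite{CV07}). Usually these signs can be changed by altering the twist at one place. The point of Theorem \ref{thm:fail} is to construct parameters for which one such sign is insensitive to the twist at all places but one, and is prescribed at the remaining place by the member $\pi_{v_0}$ of the local packet. The Brauer class in Theorem \ref{thm:slice} is of the type familiar from Ch\^atelet surfaces (\cite{CTSS}). A different Brauer-Manin obstruction, to embedding maximal tori in classical groups, is studied in \cite{BLP}.

Our results concern rational orbits; we make no claim that the partitions occurring on the two sides of \eqref{incl} differ. As in \cite{JLLMZ}, we use the endoscopic classification, and we refer to \cite{AGI+} for the results on which it depends. Theorem \ref{thm:slice} is independent of it.

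The paper is organized as follows. Section \ref{sec:WS} collects the facts we need on root numbers and Bessel periods. We prove Theorem \ref{thm:obs} in Section \ref{sec:RO} and Theorem \ref{thm:slice} in Section \ref{sec:SS}. The parameters behind Theorem \ref{thm:fail} are constructed in Section \ref{sec:CP}. In Section \ref{sec:PF} we prove Theorem \ref{thm:fail}, Theorem \ref{thm:only} and Corollary \ref{cor:twins}.

\section{Wavefront Sets and Bessel Periods}\label{sec:WS}

Write $K=F(\delta)$ with $\delta^2=d\in F^\times$. Let $c$ be the generator of $\Gal(K/F)$, $\Nm$ the norm map, and $\eta$ the quadratic character attached to $K/F$. A place of $F$ is {\it non-split} if $K_v=K\otimes_FF_v$ is a field, and {\it inert} if it is moreover finite and unramified in $K$. Fix a non-trivial character $\psi$ of $F\backslash\BA$.

\subsection{The subregular Fourier coefficient}\label{ssec:FC}

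Let $\BH$ be the hyperbolic plane, $V=\BH^n\oplus\langle1\rangle$ and $G=\SO(V)$. Since $\langle 1,-d,d\rangle\cong\BH\oplus\langle1\rangle$, we may write
\begin{equation}\label{VUW}
V=U\oplus W,\qquad U=\BH^{n-1}\oplus\langle d\rangle,\qquad W=(K,\Nm).
\end{equation}
Let $\{h,e,f\}$ be a principal $\mathfrak{sl}_2$-triple in $\so(U)$, and let $\CO_K$ be the $G(F)$-orbit of $f$. The grading of $\Fg=\so(V)$ by $h$ is even. Put $N=\exp(\Fg_{\geq2})$ and $\psi_f(\exp x)=\psi(\tr(fx))$. The torus $T=\SO(W)\cong K^\times/F^\times$ normalizes $N$ and fixes $\psi_f$. For a cusp form $\phi$ on $G(\BA)$ and a character $\chi$ of $T(F)\backslash T(\BA)$, put
\[
\CF(\phi)(g)=\int_{N(F)\backslash N(\BA)}\phi(ug)\psi_f(u)^{-1}\,du,
\qquad
\CP_\chi(\phi)=\int_{T(F)\backslash T(\BA)}\CF(\phi)(t)\chi(t)\,dt.
\]
By definition, $\CO_K\in\wf(\pi)$ if $\CF$ is nonzero on $\pi$. As $T(F)\backslash T(\BA)$ is compact and abelian, this holds if and only if some $\CP_\chi$ is nonzero on $\pi$. Locally, $\CX_v(\pi,K)$ is the set of unitary characters $\chi_v$ of $T(F_v)$ such that
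\[
\Hom_{T(F_v)N(F_v)}(\pi_v\otimes\chi_v,\psi_f)\neq0.
\]

We view characters of $T$ as characters of $\BA_K^\times$ or $K_v^\times$. A Hecke character $\xi$ of $K$ is {\it conjugate symplectic} if $\xi|_{\BA^\times}=\eta$, and we use the same term locally. Such characters exist and form a coset of the group of characters of $T$. Both kinds of characters are inverted by $c$.

\begin{lem}\label{lem:extend}
For each non-split place $v$ let $\chi_v$ be a character of $T(F_v)$, trivial for almost all $v$. Then some character of $T(F)\backslash T(\BA)$ has component $\chi_v$ at every non-split place.
\end{lem}

\begin{proof}
The product of the groups $T(F_v)$ over all non-split $v$ is a compact subgroup of $T(\BA)$. It meets $T(F)$ trivially, since its elements have trivial components at the split places. Hence it is a closed subgroup of $T(F)\backslash T(\BA)$, and its continuous character $\prod\chi_v$ extends.
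\end{proof}

\subsection{Local root numbers}\label{ssec:eps}

Put $\psi_K(x)=\psi(\tr_{K/F}(\delta x))$. This character is trivial on $\BA$. For a conjugate self-dual representation $M$ of the Weil-Deligne group of $K_v$, or for the corresponding representation of a general linear group, set
\[
\eps_v(M):=\prod_{w\mid v}\eps(1/2,M_w,\psi_{K,w}).
\]
By \cite[Section 5]{GGP}, we have $\eps_v(M)=1$ if $v$ is split, and in general
\begin{equation}\label{hyp}
\eps_v(M)^2=1,\qquad \eps_v(M'\oplus{}^cM'^{\vee})=1\quad\text{for every }M'.
\end{equation}
Twisting by a character $\chi_v$ of $T(F_v)$ preserves conjugate self-duality, and it preserves the class of representations of the form $M'\oplus{}^cM'^\vee$. We write $\sigma_K$ for the restriction to $K_v$ of a representation $\sigma$ of the Weil-Deligne group of $F_v$. If $\sigma$ is symplectic of dimension $2k$, then
\begin{equation}\label{compare}
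\eps_v(\sigma_K\otimes\chi_v)=\eta_v(-1)^k\,\eps(1/2,\sigma\otimes\Ind\,\chi_v,\psi_v).
\end{equation}
Indeed, the Langlands constant of $K_v/F_v$ has square $\eta_v(-1)$, and $\det(\sigma_K\otimes\chi_v)(\delta)=\chi_v(d)^k=1$.

\begin{lem}\label{lem:local}
Let $v$ be a non-split place.
\begin{enumerate}
\item Given finitely many irreducible symplectic representations $\sigma$, there is a character $\chi_v$ of $T(F_v)$ with $\eps_v(\sigma_K\otimes\chi_v)=1$ for all of them.
\item Let $v$ be finite, and let $\xi$ be a conjugate symplectic character of $K_v^\times$ with $\xi^2\neq1$. Then $\sigma=\Ind\,\xi$ is irreducible and symplectic, and for some $\chi_v$ we have
\[
\eps_v(\sigma_K\otimes\chi_v)=\eps_v(\xi\chi_v)\,\eps_v(\xi^{-1}\chi_v)=-1.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $v$ is finite, take $\chi_v$ highly ramified. Since $\det\sigma_K=1$, Deligne's stability formula (\cite[4.16]{De73}) gives $\eps_v(\sigma_K\otimes\chi_v)=\eps_v(\chi_v)^{\dim\sigma}=1$. If $v$ is real, put $\varsigma_a(z)=(z/|z|)^a$. For odd $a$ we have
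\begin{equation}\label{real}
\eps_v(\varsigma_a)=\eps_v(\varsigma_1)\,\mathrm{sgn}(a).
\end{equation}
Now $\sigma_K=\varsigma_a\oplus\varsigma_{-a}$ with $a$ odd, and we take $\chi_v=\varsigma_b$ with $b$ even and large.

(2) The representation $\sigma$ is irreducible because $\xi^c=\xi^{-1}\neq\xi$, and its determinant is trivial. By the theorem of Tunnell and Saito (\cite{Tu83,Sa93}), the right hand side of \eqref{compare} is $-1$ exactly when $\chi_v$ occurs in the representation of the quaternion division algebra with parameter $\sigma$. Some character of $T(F_v)$ does occur there.
\end{proof}

\subsection{Generic parameters}\label{ssec:par}

A generic Arthur parameter of $G$ is a formal sum $\varphi=\tau_1\boxplus\cdots\boxplus\tau_s$ of distinct unitary cuspidal representations $\tau_i$ of $\GL_{2n_i}(\BA)$, such that $\sum n_i=n$ and each partial exterior square $L$-function has a pole at $1$. Let $\varphi_v=\oplus_i\tau_{i,v}$ be its localization at $v$. A character $\theta_v$ of the component group of $\varphi_v$ is a choice of a sign $\theta_v(\sigma)$ for each irreducible symplectic $\sigma$ occurring in $\varphi_v$. For a subrepresentation $M\subset\varphi_v$ put
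\[
\theta_v(M):=\prod_\sigma\theta_v(\sigma)^{\dim\Hom(\sigma,M)}.
\]
The $L$-packet of $G(F_v)$ consists of representations $\pi(\varphi_v,\theta_v)$ indexed by the $\theta_v$ with $\theta_v(\varphi_v)=1$. If $\varphi_v$ is bounded, they are tempered, and $\pi(\varphi_v,\theta_v)$ is generic exactly when $\theta_v$ is trivial. We use the following three results.

\begin{thm}[{Multiplicity Formula, \cite[Theorem 1.5.2]{Ar}}]\label{thm:AMF}
Let $\theta_v$ be trivial for almost all $v$. Then $\otimes_v\pi(\varphi_v,\theta_v)$ occurs in the discrete spectrum of $G$ if and only if $\prod_v\theta_v(\tau_{i,v})=1$ for all $i$, and in that case its multiplicity is one.
\end{thm}

By \cite{Wa84}, a discrete automorphic representation that is tempered at the archimedean places is cuspidal.

\begin{thm}[{Local Gan-Gross-Prasad, \cite{W12,MW12,CL,Ch}}]\label{thm:LGGP}
Let $\chi_v$ be a unitary character of $T(F_v)$. Among the representations with parameter $\varphi_v$ of the relevant pure inner forms of $G\times T$, exactly one has a Bessel model for $\chi_v$. It is given by
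\begin{equation}\label{GGPsign}
\theta_v(\sigma)=\eps_v(\sigma_K\otimes\chi_v)\quad\text{for all irreducible symplectic }\sigma\subset\varphi_v.
\end{equation}
In particular, if $\pi_v=\pi(\varphi_v,\theta_v)$, then $\chi_v\in\CX_v(\pi,K)$ if and only if \eqref{GGPsign} holds.
\end{thm}

We have used \eqref{compare} to rewrite the distinguished character of \cite{GGP}. At a split place, $\CX_v(\pi,K)$ consists of all unitary characters if $\theta_v$ is trivial, and is empty otherwise.

For a character $\chi$ of $T(F)\backslash T(\BA)$, the complete tensor product $L$-function is
\begin{equation}\label{factor}
L(s,\varphi\times\chi)=\prod_\Pi L(s,\Pi\otimes\chi),
\end{equation}
where $\Pi$ runs over the cuspidal constituents of the base changes $\tau_{i,K}$.

\begin{thm}[{Global Gan-Gross-Prasad, \cite[Theorem 5.7 and Corollary 6.11]{JZ20}}]\label{thm:GGGP}
\mbox{}
\begin{enumerate}
\item If $\CP_\chi$ is nonzero on a cuspidal representation with parameter $\varphi$, then $L(1/2,\varphi\times\chi)\neq0$.
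\item If $L(1/2,\varphi\times\chi)\neq0$, then some cuspidal representation with parameter $\varphi$, on some relevant pure inner form, has a nonzero Bessel period against $\chi$.
\end{enumerate}
\end{thm}

Part (2) is used only for Theorem \ref{thm:only} and Corollary \ref{cor:twins}.

\section{The Reciprocity Obstruction}\label{sec:RO}

In this section $\pi=\otimes_v\pi(\varphi_v,\theta_v)$ is cuspidal with generic parameter $\varphi$.

\subsection{The two kinds of signs}

We first show that the root numbers of the summands of $\varphi$ impose no condition.

\begin{prop}\label{prop:visible}
For every $\chi\in\CX(\pi,K)$ and every $i$, we have $\prod_v\eps_v(\tau_{i,K}\otimes\chi_v)=1$.
\end{prop}

\begin{proof}
The symplectic representation $\tau_{i,v}$ is a sum of irreducible symplectic representations and a representation of the form $M\oplus M^\vee$. By \eqref{hyp}, the latter contributes $1$ to $\eps_v(\tau_{i,K}\otimes\chi_v)$. Hence \eqref{GGPsign} gives $\eps_v(\tau_{i,K}\otimes\chi_v)=\theta_v(\tau_{i,v})$, and we apply Theorem \ref{thm:AMF}.
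\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
If $\CO_K\in\wf(\pi)$, then some $\CP_\chi$ is nonzero on $\pi$, and the components of $\chi$ form an element of $\CX(\pi,K)$. Each factor of \eqref{factor} is holomorphic at $s=1/2$, so each is nonzero there by Theorem \ref{thm:GGGP}(1). For $\Pi\in\CJ(\pi,K)$ we have $(\Pi\otimes\chi)^\vee\cong(\Pi\otimes\chi)^c$, and the functional equation reads
\[
L(1/2,\Pi\otimes\chi)=\Big(\prod_v\eps_v(\Pi\otimes\chi_v)\Big)L(1/2,\Pi\otimes\chi).
\]
Thus $\chi\in\CX(\pi,K)^\eps$. If no $\tau_i$ is induced from $K$, then each $\tau_{i,K}$ is cuspidal (\cite{AC}), and the second assertion follows from Proposition \ref{prop:visible}.
\end{proof}

When $\tau_{i,K}=\Pi\boxplus\Pi^c$ with $\Pi$ conjugate self-dual, Proposition \ref{prop:visible} only says that the signs of $\Pi$ and $\Pi^c$ agree. They may both be $-1$ for every $\chi\in\CX(\pi,K)$.

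\subsection{An example: Siegel modular forms}

Let $F=\BQ$ and $n=2$, so that $G=\mathrm{PGSp}_4$. Let $K$ be imaginary quadratic, $p$ an inert prime, and $k\geq3$. By Lemma \ref{lem:extend} there are conjugate symplectic Hecke characters $\xi_1,\xi_2$ of $K$ with
\[
\xi_{1,\infty}=\varsigma_1,\qquad\xi_{2,\infty}=\varsigma_{2k-3},\qquad\xi_{2,p}=\xi_{1,p}^{-1}\neq\xi_{1,p},
\]
which agree at all other non-split places. Put $\tau_i=\AI(\xi_i)$, where $\AI$ is automorphic induction. Let $\theta_v(\tau_{1,v})=\theta_v(\tau_{2,v})=-1$ for $v=p,\infty$, and let $\theta_v$ be trivial otherwise. The resulting $\pi$ is a Yoshida lift, generated by holomorphic Siegel cusp forms of weight $k$.

By \eqref{real} we have $\CX_\infty(\pi,K)=\{1\}$, and by Lemma \ref{lem:local} all the other sets $\CX_v(\pi,K)$ are non-empty. For $\chi\in\CX(\pi,K)$, the sign $\eps_v(\xi_1\chi_v)\eps_v(\xi_2\chi_v)$ equals $\theta_p(\tau_{1,p})=-1$ at $v=p$ and equals $1$ at every other place. Hence $\CX(\pi,K)^\eps=\emptyset$. In classical terms, the Fourier coefficient at a binary quadratic form $S$ vanishes, for every Siegel modular form in $\pi$, whenever $\BQ(\sqrt{-\det S})=K$.

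\section{Slodowy Slices and the Brauer Group}\label{sec:SS}

In this section we prove Theorem \ref{thm:slice}. Let $Y$ be the intersection of the Slodowy slice at $f$ with the geometric adjoint orbit of $X$. It is smooth, and the map $g\mapsto\Ad(g)X$ makes $Z=Z(X,f)$ a torsor over $Y$ under the centralizer $T_X$ of $X$.

\subsection{The subregular slice}

We keep the decomposition \eqref{VUW} and write $(\ ,\ )$ for the bilinear form, so that $(w,w)=\Nm(w)$ on $W$. Let $u$ span the kernel of $e$ on $U$. The elements of $f+\Fg^e$ are
\[
X'=A+t\delta+u\wedge w,\qquad A\in f+\so(U)^e,\quad t\text{ a scalar},\quad w\in W.
\]
Here $t\delta$ acts on $W$ by multiplication, and $(u\wedge w)(x)=(w,x)u-(u,x)w$. Write $\det(z-X')=zP(z^2)$ and $\det(z-A)=zQ(z^2)$, and put
\[
c_0:=(u,f^{2n-2}u)\in(-1)^{n-1}d\,F^{\times2}\subset d^n\,\Nm(K^\times).
\]

\begin{lem}\label{lem:slice}
We have
\begin{align}
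P(x)&=Q(x)(x-dt^2)+c_0\Nm(w),\label{charpoly}\\
(u,(z-X')^{-1}u)&=\frac{c_0(z^2-dt^2)}{zP(z^2)}.\label{resolvent}
\end{align}
For fixed $P$, the map $X'\mapsto(t,w)$ is an isomorphism onto the surface $c_0\Nm(w)=P(dt^2)$.
\end{lem}

\begin{proof}
Put $a(z)=(u,(z-A)^{-1}u)$ and $b(z)=(w,(z-t\delta)^{-1}w)$. The grading by $h$ shows that $(u,A^ku)$ is $0$ for $k<2n-2$ and is $c_0$ for $k=2n-2$. Since $a(z)\det(z-A)$ is a polynomial, we get
\[
a(z)=\frac{c_0}{zQ(z^2)},\qquad\text{while}\qquad b(z)=\frac{z\Nm(w)}{z^2-dt^2}.
\]
Now $X'$ is a rank two perturbation of $A+t\delta$. Solving the resulting $2\times2$ linear system gives
\[
\det(z-X')=zQ(z^2)(z^2-dt^2)(1+ab),\qquad (u,(z-X')^{-1}u)=\frac{a}{1+ab}.
\]
These are \eqref{charpoly} and \eqref{resolvent}. Finally, $(P,t)$ determines $Q$ by \eqref{charpoly}, and $A\mapsto Q$ is an isomorphism onto the monic polynomials of degree $n-1$ by Kostant's theorem.
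\end{proof}

Let $r\in F^\times$ with $r\neq\pm1$, and choose $\gamma_3,\dots,\gamma_n\in F^\times$ with distinct squares. We take
\[
P(x)=(x-d)(x-dr^2)\prod_{j=3}^n(x-\gamma_j^2).
\]
Every element with characteristic polynomial $zP(z^2)$ is regular semisimple. After rescaling $w$ by an element of $K^\times$, the surface $Y$ becomes
\begin{equation}\label{chatelet}
\Nm(w)=(t^2-1)(t^2-r^2)\prod_{j=3}^n\Nm(t+\gamma_j/\delta).
\end{equation}
It is geometrically irreducible.

Let $F'$ be $F$ or a completion of $F$, and let $X'\in\Fg(F')$ have characteristic polynomial $zP(z^2)$. For $\beta\in\{1,r\}$, the operator $X'/\beta$ makes $V_\beta=\ker(X'^2-d\beta^2)$ a free $K\otimes F'$-module of rank one. The quadratic form on $V_\beta$ is $a_\beta\Nm$, with $a_\beta\in F'^\times$ well defined modulo norms. The orthogonal complement of $V_1\oplus V_r$ is a sum of $n-2$ hyperbolic planes, on which $X'=\mathrm{diag}(\gamma_j,-\gamma_j)$, and the line $\ker X'$, whose isometry class is determined by the discriminant of $V$. Since $\mathrm{O}(V)=G\times\{\pm1\}$, the pair $(a_1,a_r)$ determines the $G(F')$-orbit of $X'$.

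Suppose that $X'$ lies in the slice, and let $u_\beta$ be the projection of $u$ to $V_\beta$. The contribution of $V_\beta$ to the left hand side of \eqref{resolvent} is $z(u_\beta,u_\beta)/(z^2-d\beta^2)$. Comparing residues, we find for $t\neq\pm\beta$ that
\begin{equation}\label{invariant}
a_\beta\equiv(u_\beta,u_\beta)=k_\beta\,(t^2-\beta^2),\qquad k_\beta:=-\frac{c_0}{\beta^2P'(d\beta^2)}\in F^\times.
\end{equation}

\subsection{Proof of Theorem \ref{thm:slice}(1)}

Write $(d,\cdot)_v$ for the Hilbert symbol and $\varpi_v$ for a uniformizer at $v$. Fix two odd inert places $v_1,v_2$, and $b\in F^\times$ with $(d,b)_v=-1$ exactly for $v=v_1,v_2$. Let $S$ consist of $v_1$, $v_2$, the dyadic places and the finite places ramified in $K$.

\medskip
\noindent(i) {\it Choice of $r$.} There is an $r\in F^\times$ that is a unit at every inert place and satisfies
\[
r\equiv1\bmod 8\varpi_v^2\quad(v\in S,\ v\neq v_2),\qquad r\equiv-1\bmod\varpi_{v_2}^2.
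\]
Indeed, $-1$ is the norm of a unit $y_2$ of $K_{v_2}$. By Dirichlet's theorem for ray classes of $K$, there is a $y\in K^\times$, close to $y_2$ at $v_2$ and close to $1$ above the other places of $S$, that generates a prime ideal split over $F$. Take $r=\Nm(y)$. The congruences at $v_1$ and $v_2$ show that $r\neq\pm1$.

\medskip
\noindent(ii) {\it Local points and choice of $X$.} For every $v$ there is a $t\in F_v$ such that the right hand side of \eqref{chatelet} is nonzero and
\begin{equation}\label{Tclass}
(d,t^2-1)_v=(d,t^2-r^2)_v=(d,b)_v.
\end{equation}
Take $t=1+\varpi_v$ for $v=v_1,v_2$, and take $|t|_v$ large otherwise. The right hand side of \eqref{chatelet} is then a norm, so we obtain $X_v\in Y(F_v)$. By \eqref{invariant} its invariants are $(k_1b,k_rb)$. Consider over $F$ the space and the skew operator
\[
V'=\langle a_0\rangle\oplus(K,k_1b\Nm)\oplus(K,k_rb\Nm)\oplus\BH^{n-2},
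\qquad
X=0\oplus\delta\oplus r\delta\oplus\bigoplus_j\mathrm{diag}(\gamma_j,-\gamma_j),
\]
where $a_0$ is chosen so that $V'$ and $V$ have the same discriminant. Over each $F_v$, the pair $(V',X)$ is isomorphic to $(V,X_v)$. By the Hasse-Minkowski theorem we may identify $V'$ with $V$. Then $X\in\Fg(F)$, and $Z(X,f)$ has points over every $F_v$ when $G'=G$.

If $n\geq3$, the centralizer of $X$ contains the special orthogonal group of a hyperbolic plane, on which the spinor norm is surjective. The $G(F_v)$-orbit of $X$ is therefore a single $\Spin(V)(F_v)$-orbit, and the same conclusion holds for $G'=\Spin(V)$.

\medskip
\noindent(iii) {\it The Brauer class.} By \eqref{chatelet}, we have an equality of quaternion algebras
\[
\alpha:=\big(d,(t-1)(t-r)\big)=\big(d,(t+1)(t+r)\big)\quad\text{in }\Br(F(Y)).
\]
At every point of $Y$ one of these two functions is invertible, so $\alpha\in\Br(Y)$. We claim that on the image of $Z(F_v)$ in $Y(F_v)$, the class $\alpha$ is non-trivial at every point if $v=v_2$, and trivial at every point if $v\neq v_2$.

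This image is open, the points with $t\notin\{\pm1,\pm r\}$ are dense in it, and the value of $\alpha$ is locally constant. It suffices to consider such points, and by \eqref{invariant} they satisfy \eqref{Tclass}. There is nothing to prove if $v$ is split.
\begin{itemize}
\item Let $v$ be real and non-split. Then $t^2>\max(1,r^2)$, so $(t-1)(t-r)>0$.
\item Let $v\notin S$ be inert. If $|t|_v>1$, then $(t-1)(t-r)$ has even valuation. If $|t|_v\leq1$ and $\beta\in\{1,r\}$, then one of $t\pm\beta$ is a unit, and $t^2-\beta^2$ has even valuation by \eqref{Tclass}. So $t-\beta$ has even valuation.
\item Let $v\in S$ and $v\neq v_2$. Since $\max(|t-1|_v,|t+1|_v)\geq|2|_v$, one of $(t-r)/(t-1)$ and $(t+r)/(t+1)$ is congruent to $1$ modulo $4\varpi_v$, and hence is a square. The corresponding expression for $\alpha$ is trivial.
\item Let $v=v_2$. In the same way, one of $(t-r)/(t+1)$ and $(t+r)/(t-1)$ is a square. In both cases the value of $\alpha$ is $(d,t^2-1)_v=-1$.
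\end{itemize}
This proves the claim. The local invariants of $\alpha$ at any adelic point of $Z$ thus add up to $1/2$, and $Z(F)=\emptyset$.\qed

\begin{rmk}
The following dictionary motivated our construction, although no proof depends on it. The symbol $(d,t-\beta)_v$ corresponds to a root number $\eps_v(\xi\chi_v)$, as \eqref{real} makes visible at a real place. Condition \eqref{Tclass}, which only involves $(t-\beta)(t+\beta)$, corresponds to \eqref{GGPsign}. The class $\alpha$ separates $t-\beta$ from $t+\beta$, just as \eqref{Xeps} separates $\Pi$ from $\Pi^c$.
\end{rmk}

\subsection{Proof of Theorem \ref{thm:slice}(2)}

We first work over $\BC$. Let $\CB$ be the flag variety and $\CB_f$ the Springer fiber of $f$. A Borel subgroup containing $T_X$ gives a map $Y\subset G'/T_X\to\CB$. The simultaneous resolution of the slice is a topologically trivial family, with $Y$ as a general fiber, whose central fiber retracts onto $\CB_f$ (\cite{Sl80}). Hence
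\[
H^*(Y,\BZ)\cong H^*(\CB_f,\BZ),
\]
compatibly with the maps from $H^*(\CB,\BZ)$. In particular $Y$ is connected. By \cite{DLP}, these groups are torsion free and vanish in odd degrees.

Since $f$ is non-regular, it lies in the closure of the subregular orbit. For each simple root, it therefore lies in the nilradical of some parabolic subalgebra of semisimple rank one of that type, and so $\CB_f$ contains a line of that type. The classes of these lines form a basis of $H_2(\CB,\BZ)$. Thus $H_2(\CB_f,\BZ)\to H_2(\CB,\BZ)$ is surjective. For the orbits under consideration, the two groups have the same rank by \cite[Theorem 1.3]{LNSS}, so the map is bijective. As $G'$ is simply connected, it follows that the transgression
\[
H^1(T_X,\BZ)=X^*(T_X)\cong H^2(\CB,\BZ)\longrightarrow H^2(Y,\BZ)
\]
of the torsor $Z\to Y$ is an isomorphism.

Consider the Leray spectral sequence of $Z\to Y$ with coefficients in $\BZ/m$, and put $\Lambda=X^*(T_X)/m$. We have $E_2^{1,0}=E_2^{1,1}=0$. The differential $E_2^{0,1}\to E_2^{2,0}$ is bijective. The differential $E_2^{0,2}\to E_2^{2,1}$ is the map $\wedge^2\Lambda\to\Lambda\otimes\Lambda$ sending $x\wedge y$ to $x\otimes y-y\otimes x$, which is injective. Therefore $Z$ is geometrically connected and
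\[
H^1(Z_{\overline F},\mu_m)=H^2(Z_{\overline F},\mu_m)=0\quad\text{for all }m.
\]
By the Hochschild-Serre spectral sequence, $H^2(F,\mu_m)\to H^2(Z,\mu_m)$ is an isomorphism. The Kummer sequence now shows that $\Br(F)[m]\to\Br(Z)[m]$ is surjective. Since $Z$ is smooth, $\Br(Z)$ is a torsion group, and the assertion follows.\qed

\section{Construction of Parameters}\label{sec:CP}

We now construct cuspidal parameters that carry a root number which is insensitive to twisting at all places but one.

\begin{prop}\label{prop:block}
Let $v_0$ be an inert place, $\xi$ a conjugate symplectic character of $K_{v_0}^\times$ with $\xi^2\neq1$, and $\sigma=\Ind\,\xi$. Let $m\geq2$ be even. There are infinitely many cuspidal representations $\tau$ of $\GL_{2m}(\BA)$ with the following properties.
\begin{enumerate}
\item $\tau$ is of symplectic type and everywhere tempered, and $\tau_{v_0}=\sigma^{\oplus m}$.
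\item $\tau_K=\Pi\boxplus\Pi^c$, where $\Pi$ is cuspidal and conjugate self-dual.
\item For every place $v$ and every character $\chi_v$ of $T(F_v)$,
\[
\eps_v(\Pi\otimes\chi_v)=
\begin{cases}
\eps_{v_0}(\sigma_K\otimes\chi_{v_0}),&\text{if }v=v_0,\\
1,&\text{if }v\neq v_0.
\end{cases}
\]
\end{enumerate}
\end{prop}

\begin{proof}
Fix a second inert place $v_1$. By Lemma \ref{lem:extend}, there is a conjugate symplectic Hecke character $\xi_0$ of $K$ with $\xi_{0,v_0}=\xi$ and $\xi_{0,v_1}^2\neq1$.

\medskip
\noindent(i) {\it An auxiliary cyclic extension.} Let $\Sigma$ be the set of rational primes below $v_0$, $v_1$ and the finite places ramified in $K/F$. Choose a prime $\ell\notin\Sigma$ that splits completely in $K$ and in $\BQ(\mu_{2m},\,p^{1/m}:p\in\Sigma)$. Then $\ell\equiv1\bmod 2m$, and $-1$ and all $p\in\Sigma$ are $m$-th powers modulo $\ell$. Let $L$ be the compositum of $F$ with the subfield of $\BQ(\mu_\ell)$ of degree $m$.

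The extension $L/F$ is cyclic of degree $m$. It is totally ramified above $\ell$, unramified elsewhere, and linearly disjoint from $K$. The archimedean places and the places above $\Sigma$ split completely in $L$. The places above $\ell$ split in $K$. Hence every non-split place $v$ either splits completely in $L$, or is finite and unramified in $LK$.

\medskip
\noindent(ii) {\it The representation.} Fix a place $w_0$ of $L$ above $v_0$. By Lemma \ref{lem:extend} for $LK/L$, there is a character $\mu$ of $T(L)\backslash T(\BA_L)$ with $\mu_{w_0}=\xi^{-2}$ that is trivial at every other place of $L$ not split in $LK$. Put
\[
\Xi:=(\xi_0\circ\Nm_{LK/K})\cdot\mu,\qquad M:=\Ind_{W_{LK}}^{W_K}\Xi,\qquad \rho:=\Ind_{W_{LK}}^{W_F}\Xi,
\]
where $W_\bullet$ denotes the global Weil group. The character $\Xi$ is conjugate symplectic for $LK/L$. Hence $M$ is conjugate self-dual. Also $\Ind_{W_{LK}}^{W_L}\Xi$ has trivial determinant, so $\rho$ is symplectic.

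We check that the stabilizer of $\Xi$ in $\Gal(LK/F)=\Gal(L/F)\times\langle c\rangle$ is trivial. All components of $\Xi$ above $v_1$ equal $\xi_{0,v_1}$. An element $(g,c)$ replaces them by $\xi_{0,v_1}^{-1}$, and so does not fix $\Xi$. Above $v_0$, the component of $\Xi$ is $\xi^{-1}$ at $w_0$ and $\xi$ at the other $m-1$ places. An element $(g,1)$ with $g\neq1$ moves $w_0$, and so does not fix $\Xi$ either. Thus $\rho$ and $M$ are irreducible.

By cyclic automorphic induction (\cite{AC,He12}), $\rho$ and $M$ correspond at every place to cuspidal representations $\tau$ and $\Pi$. They satisfy (1) and (2). Since $\rho$ is invariant under twisting by the characters of $\Gal(L/F)$, it is ramified above $\ell$. Varying $\ell$ therefore gives infinitely many $\tau$.

\medskip
\noindent(iii) {\it The local signs.} Property (3) is clear at the split places. At $v_0$ we have $M_{v_0}=\xi^{\oplus(m-1)}\oplus\xi^{-1}$. As $m$ is even, \eqref{hyp} gives
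\[
\eps_{v_0}(M\otimes\chi_{v_0})=\eps_{v_0}(\xi\chi_{v_0})\,\eps_{v_0}(\xi^{-1}\chi_{v_0})=\eps_{v_0}(\sigma_K\otimes\chi_{v_0}).
\]
Let $v\neq v_0$ be non-split, and let $k=[L_w:F_v]$ for $w\mid v$. The representation $M_v$ is the sum of the inductions of the components of $\Xi$ above $v$.

If $k$ is odd, no place $w\mid v$ splits in $LK$, so $\mu$ is trivial above $v$. Then $M_v$ is a sum of $m/k$ copies of one conjugate self-dual representation, and $m/k$ is even.

If $k$ is even, then $v$ is finite and unramified in $LK$ by (i), so $K_v\subset L_w$. Each $w\mid v$ splits in $LK$ into two places exchanged by $c$. Since $\Xi^c=\Xi^{-1}$, we get $M_v\cong M'\oplus{}^cM'^\vee$ for some $M'$.

In both cases $\eps_v(M\otimes\chi_v)=1$ for all $\chi_v$, by \eqref{hyp}.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:PF}

\subsection{Proof of Theorem \ref{thm:fail}}

Identify all the fields $K_{j,v_0}$ with the unramified quadratic extension $E$ of $F_{v_0}$. Fix a conjugate symplectic character $\xi$ of $E^\times$ with $\xi^2\neq1$, and put $\sigma=\Ind\,\xi$. Choose even integers $m_1,\dots,m_r\geq2$ with sum $2\lfloor n/2\rfloor$. Proposition \ref{prop:block}, applied to each $(K_j,\xi,m_j)$, gives pairwise distinct representations $\tau_j$ of $\GL_{2m_j}(\BA)$, with associated representations $\Pi_j$ over $K_j$.

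If $n$ is even, put $\varphi=\tau_1\boxplus\cdots\boxplus\tau_r$. If $n$ is odd, add the summand $\tau_0=\AI(\xi')$, where $\xi'$ is a conjugate symplectic character, with $\xi'^2\neq1$, of a quadratic extension of $F$ in which $v_0$ splits. In both cases $\varphi$ is a generic Arthur parameter of $G$, all $\varphi_v$ are bounded, and $\sigma$ is the only irreducible symplectic summand of $\varphi_{v_0}$.

Define $\theta_{v_0}(\sigma)=-1$, and let $\theta_v$ be trivial for $v\neq v_0$. The multiplicity of $\sigma$ in each $\tau_{j,v_0}$ is even. Hence $\theta_{v_0}(\tau_{j,v_0})=1$ for all $j$, and $\theta_{v_0}(\varphi_{v_0})=1$. By Theorem \ref{thm:AMF},
\[
\pi:=\otimes_v\pi(\varphi_v,\theta_v)
\]
is a discrete automorphic representation of $G(\BA)$. It satisfies (1), so it is cuspidal.

Fix $j$. By Theorem \ref{thm:LGGP}, the set $\CX_v(\pi,K_j)$ is non-empty for every $v$. This is clear if $v$ splits in $K_j$. It follows from Lemma \ref{lem:local}(2) if $v=v_0$, and from Lemma \ref{lem:local}(1) at the remaining places. Thus $\CO_{K_j}\in\wf_\loc(\pi)$. The only larger orbit is the regular one, which is excluded because $\pi_{v_0}$ is not generic. This proves (2).

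Finally, $\Pi_j\in\CJ(\pi,K_j)$. For every $\chi\in\CX(\pi,K_j)$, Proposition \ref{prop:block}(3) and \eqref{GGPsign} give
\[
\prod_v\eps_v(\Pi_j\otimes\chi_v)=\eps_{v_0}(\sigma_E\otimes\chi_{v_0})=\theta_{v_0}(\sigma)=-1.
\]
So $\CX(\pi,K_j)^\eps=\emptyset$, and (3) follows from Theorem \ref{thm:obs}. If $r=1$ and $n$ is even, then $\varphi=\tau_1$ is cuspidal.\qed

\subsection{Proof of Theorem \ref{thm:only}}

Let $F=\BQ$, let $K$ be imaginary quadratic, and fix an odd prime $p$ that splits in $K$. Let $\CN$ be the infinite group of finite order characters of the Galois group of the anticyclotomic $\BZ_p$-extension of $K$, viewed as characters of $T(\BQ)\backslash T(\BA)$. Every $\nu\in\CN$ is trivial at every non-split place $v$. Indeed, $\nu$ has odd order and is unramified outside $p$; the group $T(\BQ_v)$ is connected if $v=\infty$, and otherwise the image of the units has index at most $2$ in it.

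We use the following consequence of a theorem of T. Finis. The basic case of weight two is due to D. Rohrlich (\cite{Ro84}).

\begin{thm}[{\cite[Theorem 1.1]{Fi06}}]\label{thm:Finis}
Fix an odd integer $a$ and a positive integer $D$. Then $L(1/2,\lambda)\neq0$ for all but finitely many conjugate symplectic Hecke characters $\lambda$ of $K$ that have $\lambda_\infty=\varsigma_a$, conductor dividing $Dp^\infty$, and root number $+1$.
\end{thm}

In the situation of Theorem \ref{thm:only}, write $\tau_i=\AI(\xi_i)$ for $1\leq i\leq n$. Since $\tau_i$ has trivial central character, $\xi_i$ is conjugate symplectic, and $\CJ(\pi,K)=\{\xi_1^{\pm1},\dots,\xi_n^{\pm1}\}$. In view of Theorem \ref{thm:obs}, we assume that $(\chi_v)\in\CX(\pi,K)^\eps$ and must show that $\CO_K\in\wf(\pi)$.

At an inert place, an unramified character of $T(\BQ_v)$ is trivial. So Lemma \ref{lem:extend} gives a character $\chi$ of $T(\BQ)\backslash T(\BA)$ with component $\chi_v$ at every non-split place. At a split place, the non-empty set $\CX_v(\pi,K)$ contains all unitary characters, and all the signs $\eps_v$ equal $1$. Hence
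\[
\chi\nu\in\CX(\pi,K)^\eps\quad\text{for all }\nu\in\CN.
\]
In particular, each of the $2n$ characters $\xi_i^{\pm1}\chi\nu$ has root number $+1$. By Theorem \ref{thm:Finis} and \eqref{factor}, we have $L(1/2,\varphi\times\chi\nu)\neq0$ for all but finitely many $\nu\in\CN$. Fix such a $\nu$.

By Theorem \ref{thm:GGGP}(2), some cuspidal representation $\pi'$ with parameter $\varphi$, on a relevant pure inner form $\SO(V')\times\SO(W')$, has a nonzero Bessel period against $\chi\nu$. At every place, both $\pi'_v$ and $\pi_v$ have a Bessel model for $(\chi\nu)_v$. The uniqueness in Theorem \ref{thm:LGGP} shows that $(V',W')\cong(V,W)$ over each $\BQ_v$, and that $\pi'_v\cong\pi_v$. By the Hasse-Minkowski theorem and multiplicity one, $\pi'=\pi$. Therefore $\CO_K\in\wf(\pi)$.\qed

\subsection{Proof of Corollary \ref{cor:twins}}

For an inert prime $q$, let $\omega_q$ be the unramified conjugate symplectic character of $K_q^\times$. Then $\Ind\,\omega_q$ is a sum of two characters. Fix inert primes $q_1\neq q_2$. By Lemma \ref{lem:local}(2), for $q\in\{q_1,q_2\}$ there are a conjugate symplectic character $\lambda_q$ of $K_q^\times$ and a character $\chi_q$ of $T(\BQ_q)$ with $\eps_q(\lambda_q\chi_q)=-\eps_q(\lambda_q^{-1}\chi_q)$. Replacing $\lambda_q$ by its inverse if necessary, we may assume that
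\begin{equation}\label{match}
\eps_q(\lambda_q\chi_q)=\eps_q(\omega_q\chi_q),\qquad q=q_1,q_2.
\end{equation}

By Lemma \ref{lem:extend}, there are conjugate symplectic Hecke characters $\xi_1,\xi_2^+,\xi_2^-,\xi_3,\dots,\xi_n$ that agree with one another at every non-split place other than $q_1$ and $q_2$, and that have the following components at $q_1$ and $q_2$:
\[
\begin{array}{c|cccc}
&\xi_1&\xi_2^+&\xi_2^-&\xi_3,\dots,\xi_n\\
\hline
q_1&\lambda_{q_1}&\lambda_{q_1}&\lambda_{q_1}&\omega_{q_1}\\
q_2&\lambda_{q_2}&\lambda_{q_2}&\lambda_{q_2}^{-1}&\omega_{q_2}
\end{array}
\]
After twisting by elements of $\CN$, we may assume that these characters and their inverses are pairwise distinct. We obtain two generic parameters
\[
\varphi^\pm=\AI(\xi_1)\boxplus\AI(\xi_2^\pm)\boxplus\AI(\xi_3)\boxplus\cdots\boxplus\AI(\xi_n),
\]
whose localizations agree at all non-split places. Put $\theta_q(\Ind\,\lambda_q)=-1$ for $q=q_1,q_2$, and let $\theta_v$ be trivial otherwise. Then $\theta_v(\varphi_v^\pm)=1$ for all $v$, and the conditions of Theorem \ref{thm:AMF} hold. We get everywhere tempered cuspidal representations $\pi^\pm$ satisfying (1). They are not generic at $q_1$, so $\CO_K$ is maximal in $\wf(\pi^\pm)$ whenever it belongs to that set.

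For every $\chi'\in\CX(\pi^-,K)$, the sign $\eps_v(\xi_1\chi'_v)\eps_v(\xi_2^-\chi'_v)$ is $-1$ at $q_2$ by \eqref{GGPsign}, and is $1$ at every other place. Hence $\CX(\pi^-,K)^\eps=\emptyset$ and $\CO_K\notin\wf(\pi^-)$.

For $\pi^+$, use Lemma \ref{lem:local}(1) to complete $\chi_{q_1},\chi_{q_2}$ to a family $\chi\in\CX(\pi^+,K)$. By \eqref{match}, the product $\prod_v\eps_v(\xi\chi_v)$ takes the same value for $\xi=\xi_1,\xi_2^+,\xi_3,\dots,\xi_n$. By Proposition \ref{prop:visible}, it takes this value for their inverses too. Choose a further inert prime $q$ at which all these characters have component $\omega_q=\omega_q^{-1}$. Every character of $T(\BQ_q)$ lies in $\CX_q(\pi^+,K)$. By Lemma \ref{lem:local}(2), the sign $\eps_q(\omega_q\chi_q)$ takes both values as $\chi_q$ varies. We can therefore choose $\chi_q$ so that the common value is $+1$. Then $\chi\in\CX(\pi^+,K)^\eps$, and $\CO_K\in\wf(\pi^+)$ by Theorem \ref{thm:only}.\qed

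\end{document}
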